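# Global large-data solutions of frame-indifferent viscoelasticity without higher gradients

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove global existence for large data in finite-strain Kelvin–Voigt viscoelastodynamics of *simple* materials, in every dimension. The stress is frame-indifferent, the stored energy need not be convex in any sense, and the deformations are injective and orientation-preserving. The viscous stress may be Newtonian up to any prescribed strain rate, but must stiffen strongly at higher rates. For superexponential stiffening we allow free boundaries and self-contact. For a limiting strain rate we obtain bi-Lipschitz solutions of the clamped and periodic problems, and uniqueness on the two-dimensional torus.

## 1. The problem and the results

A simple Kelvin–Voigt body with unit reference density and no body force obeys

$$\ddot y=\operatorname{Div}P(\nabla y,\nabla\dot y),\qquad P(F,\dot F)=W'(F)+\partial_{\dot F}\zeta(F,\dot F).\tag{1}$$

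Physically, $\zeta$ must be invariant under time-dependent rotations [1], and $y(t,\cdot)$ must be injective with $\det\nabla y>0$. Whether (1) has global weak solutions for large data under these requirements, in dimension $d\ge2$, is a long-standing question [3, 24]. It is recorded as open in 2026 in [4, §2.1]. The best previous results are as follows.

- **Without frame indifference**, global weak solutions exist [11, 25]. Propagation of $H^2$ regularity and uniqueness for $d=2$ are proved in [13].
- **With frame indifference**, solutions are known in one dimension [2, 21], near equilibrium [23], for short times [17], and in the measure-valued sense [9].
- **With an additional energy depending on $\nabla^2y$**, large-data weak solutions exist in the quasistatic case [18, 22], with inertia [5], and with self-contact [8, 15].

We remove the second gradient for two classes of viscosities.

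### Constitutive assumptions

Let $d\ge2$ and let $|\cdot|$ be the Frobenius norm. Write
$$J=\det F,\qquad N(F)=|F|+|F^{-1}|,\qquad D=\operatorname{sym}(\dot FF^{-1}),\qquad e(v)=\operatorname{sym}\nabla v.$$
Throughout, $W\in C^2(GL^+(d))$, $W\ge0$, and $W(RF)=W(F)$ for $R\in SO(d)$. We take
$$\zeta(F,\dot F)=J\psi(D),\qquad \psi(E)=\tfrac12\mathbb VE:E+g(|E|),\qquad \mathbb VE=2\mu E+\lambda(\operatorname{tr}E)I,$$
with $\nu:=\min(2\mu,2\mu+d\lambda)>0$. A superposed rotation $R(t)$ replaces $D$ by $RDR^\top$, so $\zeta$ is frame-indifferent. The Cauchy stress is
$$J^{-1}PF^\top=\Sigma(F)+S(D),$$
where
$$\Sigma(F)=J^{-1}W'(F)F^\top,\qquad S(E)=\mathbb VE+Z(E),\qquad Z(E)=g'(|E|)\frac E{|E|}.$$
Both $\Sigma$ and $S$ are symmetric. The function $g$ is convex, satisfies $g(0)=g'(0)=0$, and obeys one of the following conditions.

**(G1)** $g\in C^1[0,\infty)$, $g\not\equiv0$, and $g'(r)/g(r)\to\infty$ as $r\to\infty$.

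**(G2)** $g\in C^2[0,r_*)$, $g=\infty$ on $[r_*,\infty)$, and $g''(r)\asymp(r_*-r)^{-b-2}$ near $r_*$, with $b>10d$.

Examples are $\exp((r-r_0)_+^2)-1$ and $(r-r_0)_+^3(r_*-r)^{-b}$ with $0\le r_0<r_*$. In both, the viscous stress is exactly Newtonian for $|D|\le r_0$.

Put $Q=(0,T)\times\Omega$, $\delta=\operatorname{dist}(\cdot,\partial\Omega)$, and $E_0=\int_\Omega\frac12|u_0|^2+W(\nabla y_0)$.

**Theorem A.** *Assume (G1) and $|W'(F)|\le CN(F)^p$ for some $p$. Let $\Omega$ be a bounded Lipschitz domain, let $y_0:\overline\Omega\to\mathbb R^d$ be bi-Lipschitz with $\det\nabla y_0>0$, and let $u_0\in L^2(\Omega)$. Let $\mathcal O\supset y_0(\Omega)$ be open, and set $\Gamma=\{X\in\partial\Omega:y_0(X)\notin\mathcal O\}$. Then there is a continuous $y:[0,\infty)\times\overline\Omega\to\mathbb R^d$ such that, for all finite $T$ and $q$:*

1. *$y\in W^{1,q}(0,T;W^{1,q}(\Omega))$, $\det\nabla y>0$ a.e., $(\nabla y)^{-1}\in L^\infty(0,T;L^q)$, and $P\nabla y^\top\in L^1(Q)$.*
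2. *$y(0)=y_0$, $y=y_0$ on $\Gamma$, and $y(t,\Omega)\subset\mathcal O$. Moreover $y(t,X)\ne y(t,X')$ for all $t$, all $X\in\Omega$ and all $X'\in\overline\Omega\setminus\{X\}$.*
3. *For all $\phi\in C_c^\infty([0,T)\times\mathcal O;\mathbb R^d)$,*
$$\int_QP(\nabla y,\nabla\dot y):\nabla[\phi(t,y)]=\int_Q\dot y\cdot\frac d{dt}\phi(t,y)+\int_\Omega u_0\cdot\phi(0,y_0).\tag{2}$$
4. *For a.e. $t$,*
$$\int_\Omega\Big(\tfrac12|\dot y(t)|^2+W(\nabla y(t))\Big)+\int_0^t\!\!\int_\Omega J\,S(D):D\le E_0.\tag{3}$$

Identity (2) is the balance of momentum in the deformed configuration. The choices $\mathcal O=y_0(\Omega)$, $\mathcal O=\mathbb R^d$, and $\mathcal O=\mathbb R^d\setminus y_0(\Gamma)$ with $\Gamma\subset\partial\Omega$ closed give the clamped, free, and mixed problems. For smooth solutions, (2) says that (1) holds, that the free boundary is traction-free away from contact, and that self-contact forces are equal and opposite.

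In the next theorem, either $\Omega$ is a bounded Lipschitz domain, $V=H_0^1(\Omega;\mathbb R^d)$ and $\omega=\delta^{5/4}$, or $\Omega=\mathbb R^d/\mathbb Z^d$, $V=H^1(\Omega;\mathbb R^d)$ and $\omega=1$. Put $\Phi(v)=\int_\Omega\psi(e(v))$.

**Theorem B.** *Assume (G2), with no growth condition on $W$. Let $y_0$ be an orientation-preserving bi-Lipschitz homeomorphism of $\overline\Omega$ with $\nabla y_0\in H^1$. Let $u_0=v_0\circ y_0$, where $v_0\in V$ and $\Phi(v_0)<\infty$. Then (1) has a distributional solution on $(0,\infty)\times\Omega$ with $y(0)=y_0$, $\dot y(0)=u_0$ and $y=y_0$ on $\partial\Omega$. It satisfies (3).*

*For all finite $T$ and $q$, the maps $y(t)$, $t\le T$, are uniformly bi-Lipschitz orientation-preserving homeomorphisms of $\overline\Omega$. Moreover $|D|<r_*$ a.e., and*
$$\dot y\in L^\infty(0,T;W^{1,q}),\quad\ddot y\in L^2(Q),\quad\omega\nabla^2y\in L^\infty(0,T;L^2),\quad P\in L^2(0,T;L^1).$$
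*On the two-dimensional torus the solution is unique in this class.*

**Scope.** No Young measure or defect measure occurs in either theorem. The purely linear viscosity $g\equiv0$ is not covered. In Theorem A we do not claim that $P$ itself is integrable, nor do we determine the direction of the contact force.

### Method

The starting point is the idea of Krömer and Roubíček [15]. They solve incremental problems among injective deformations, with the geometry in the dissipation frozen. They then use monotonicity only with cut-offs that avoid the contact set, so that the contact force drops out.

They apply this to the second-gradient stress. We apply it to the *viscous* stress in the deformed configuration, where it bounds oscillations of the velocity gradient by oscillations of $\nabla y$. A Gronwall argument, in the spirit of [11, 20], removes both. The argument closes because the growth of $|F|$, $|F^{-1}|$ and of differences of deformation gradients is governed by the symmetric part of the velocity gradient. Lemma 4 replaces the Neff–Pompe Korn inequality used in [15], which requires continuous $\nabla y$.

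Rapidly growing and singular viscosities have been used for compressible fluids [10, 19] and for geometrically linear solids [7].

## 2. Standard facts

For $1<q<\infty$ we use Korn's inequalities:

- $\|\nabla z\|_q\le C_q\|e(z)\|_q$ for compactly supported or periodic $z$, with $C_2=\sqrt2$.
- $\|\nabla z-(\nabla z)_B\|_{L^q(B)}\le C_q\|e(z)\|_{L^q(B)}$ on balls, where $(\cdot)_B$ denotes the mean.

On a bounded Lipschitz domain we also use the weighted Poincaré inequality [6]:
$$\inf_{c}\|f-c\|_{L^q(\Omega)}\le C\|\delta\nabla f\|_{L^q(\Omega)},\qquad f\in W^{1,q}_{\rm loc}(\Omega).\tag{4}$$

If $\dot F=AF$, then $\frac d{dt}|F|^2=2FF^\top:A$, $\frac d{dt}|F^{-1}|^2=-2F^{-\top}F^{-1}:A$, and $\dot J=J\operatorname{tr}A$. Hence
$$\Big|\frac d{dt}\log|F^{\pm1}|\Big|\le|\operatorname{sym}A|,\qquad\Big|\frac d{dt}\log J\Big|\le\sqrt d\,|\operatorname{sym}A|.\tag{5}$$

## 3. Proof of Theorem A

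Condition (G1) has three consequences:

- $e^{Mr}\le C_M+g(r)$ for every $M$.
- $g(2r)/g(r)\to\infty$ as $r\to\infty$.
- For each $s$, the function $g(r)/r^s$ is positive and increasing on some interval $[r_s,\infty)$.

With $g^*$ the convex conjugate of $g$, we also have $Z(E):E=g(|E|)+g^*(|Z(E)|)$.

### 3.1. An injective incremental scheme

Fix an integer $m>d/2+1$ and let $H=H_0^m(\mathcal O;\mathbb R^d)$. Extension by zero embeds $H$ in $C_b^1(\mathbb R^d)$. Let $\varepsilon=1/n$ with $n\ge2$, let $h>0$, and put $t_k=kh$.

Start from $y^0=y_0$ and $u^0=u_0$. Write $F^k=\nabla y^k$ and $J^k=\det F^k$. Let $v^k$ minimize over $H$ the convex, coercive, $C^1$ functional
$$\int_\Omega\frac{|v\circ y^{k-1}-u^{k-1}|^2}{2h}+\int_\Omega J^{k-1}\Big[\psi(e(v)\circ y^{k-1})+\Sigma(F^{k-1}):e(v)\circ y^{k-1}\Big]+\frac\varepsilon2\|v\|_H^2.$$
Set
$$u^k=v^k\circ y^{k-1},\qquad L^k=\nabla v^k\circ y^{k-1},\qquad D^k=\operatorname{sym}L^k,\qquad y^k=(\mathrm{id}+hv^k)\circ y^{k-1}.$$
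For all $\phi\in H$,
$$\int_\Omega\frac{u^k-u^{k-1}}h\cdot\phi(y^{k-1})+\int_\Omega J^{k-1}\big[\Sigma(F^{k-1})+S(D^k)\big]:\nabla\phi(y^{k-1})+\varepsilon(v^k,\phi)_H=0.\tag{6}$$

If $h\|\nabla v^k\|_\infty\le\frac12$, the maps $\mathrm{id}+sv^k$, $0\le s\le h$, are bi-Lipschitz diffeomorphisms of $\mathbb R^d$ that fix the complement of $\mathcal O$. Thus injectivity, orientation, confinement to $\mathcal O$ and the values on $\Gamma$ are preserved.

**Lemma 1.** *If $h$ is small enough, depending on $n$, then the scheme is defined for $t_k\le n$, $h\|\nabla v^k\|_\infty\le\varepsilon$, and*
$$\int_\Omega\Big(\tfrac12|u^k|^2+W(F^k)\Big)+h\sum_{j=1}^k\Big(\int_\Omega J^{j-1}S(D^j):D^j+\frac\varepsilon2\|v^j\|_H^2\Big)\le E_0.\tag{7}$$

*Proof.* Suppose the claims hold up to $k-1$. Constants $C_n$ below do not depend on $h$ or $k$. By (7), $h\sum_{j<k}\|\nabla v^j\|_\infty\le C_n$. Since $F^j=(I+hL^j)F^{j-1}$, it follows that $N(F^{k-1})\le C_n$.

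Testing (6) with $hv^k$ gives
$$\tfrac12\|u^k\|_2^2-\tfrac12\|u^{k-1}\|_2^2+h\!\int J^{k-1}S(D^k):D^k+\varepsilon h\|v^k\|_H^2\le-h\!\int W'(F^{k-1}):L^kF^{k-1}.$$
The right side is at most $C_nh\|v^k\|_H$. Hence $h\|v^k\|_H^2\le C_n$, and $h\|\nabla v^k\|_\infty\le C_n\sqrt h\le\varepsilon$ for small $h$.

By Taylor's formula, the right side is then at most
$$\int\big(W(F^{k-1})-W(F^k)\big)+C_nh^2\|v^k\|_H^2.$$
Taking $C_nh\le\varepsilon/2$ proves (7). ∎

Choose such an $h\le\varepsilon^2$ with $1/h\in\mathbb N$. On $(t_{k-1},t_k]$ define
$$(v_n,u_n,L_n,D_n)=(v^k,u^k,L^k,D^k),\qquad\underline y_n=y^{k-1},\qquad y_n=y^{k-1}+(t-t_{k-1})u^k.$$
Let $F_n,J_n$ and $\underline F_n,\underline J_n$ be the gradients and Jacobians of $y_n$ and $\underline y_n$. For a test function $\phi$, put $\underline\phi(t)=\phi(t_{k-1})$ on the same interval.

Fix $T\in\mathbb N$ and take $n\ge T$. Constants may depend on $T$ but not on $n$. We pass to subsequences freely; a diagonal choice gives a single limit $y$ for all $T$.

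We have $\dot y_n=u_n$ and $F_n=(I+(t-t_{k-1})L_n)\underline F_n$. Therefore
$$\dot F_n=(L_n+\mathcal R_n)F_n,\qquad\int_0^T\|\mathcal R_n\|_\infty\le2h\int_0^T\|\nabla v_n\|_\infty^2\le C\varepsilon.\tag{8}$$

Let $\Omega_n(t)=\underline y_n(t,\Omega)$, $Y_n(t,X)=(t,\underline y_n(t,X))$ and $\mathcal Q_n=Y_n(Q)$. On $\mathcal Q_n$ put
$$e_n=e(v_n),\qquad\Sigma_n=\Sigma(\underline F_n)\circ Y_n^{-1},\qquad Z_n=Z(e_n),\qquad\sigma_n=\Sigma_n+\mathbb Ve_n+Z_n.$$
By (7),
$$\int_{\mathcal Q_n}g(|e_n|)+g^*(|Z_n|)\le E_0.\tag{9}$$
For $\phi$ as in (2), summation by parts in (6) gives
$$\int_{\mathcal Q_n}\sigma_n:\nabla\underline\phi+\varepsilon\int_0^T(v_n,\underline\phi)_H=\int_Qu_n\cdot\frac d{dt}\phi(t,y_n)+\int_\Omega u_0\cdot\phi(0,y_0).\tag{10}$$
The second term is $O(\sqrt\varepsilon)$.

### 3.2. The dissipation controls the geometry

**Lemma 2.** *For all finite $M$ and $q$,*
$$\int_Qe^{M|D_n|}\le C_M,\qquad\int_\Omega\sup_{t\le T}N(F_n)^q\le C_q.$$

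*Proof.* For fixed $X$ set
$$a=\int_0^T|D_n|\,dt,\qquad\Xi=\frac1T\int_0^Te^{M|D_n|}dt,\qquad\gamma=\int_0^T\underline J_n\,g(|D_n|)\,dt.$$
Jensen's inequality gives $e^{Ma/T}\le\Xi$. For $M\ge2\sqrt d\,T$, (5) and (8) yield $\underline J_n^{-1}\le Ce^{\sqrt d\,a}\le C\Xi^{1/2}$. Thus
$$\Xi\le C_M+\frac1T\int_0^Tg(|D_n|)\,dt\le C_M+C\Xi^{1/2}\gamma.$$
Since $1\le\Xi<\infty$ and $\int_\Omega\gamma\le E_0$, we obtain $\int_\Omega\Xi^{1/2}\le C_M$.

Both $\frac1T\int_0^Te^{M|D_n|/2}dt$ and $e^{Ma/(2T)}$ are at most $\Xi^{1/2}$. Finally, $N(F_n)\le Ce^a$ by (5) and (8), and $M$ is arbitrarily large. ∎

Consequently $|\Omega_n(t)|\le C$, and $e_n,\Sigma_n$ are bounded in every $L^q(\mathcal Q_n)$. The Cauchy–Schwarz inequality and the bound on $\int_\Omega J_n^{-1}$ give
$$\|f\circ y_n(t)\|_{L^q(\Omega)}\le C\|f\|_{L^{2q}(y_n(t,\Omega))}.\tag{11}$$
Since $\underline y_n(t)=y_n(t_{k-1})$, estimates for $y_n(t)$ that are uniform in $t$ also hold for $\underline y_n(t)$.

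**Lemma 3.** *For every $\alpha>0$ there is $c_\alpha>0$ such that*
$$B(y_n(t,X),c_\alpha r^{1+\alpha})\subset y_n(t,B(X,r))\qquad\text{for }0<r\le\delta(X).$$

*Proof.* Let $R$ be the radius of the largest ball about $y_n(t,X)$ contained in the right side. Some point on its boundary has a preimage at distance $r$ from $X$. By Lemma 2, $\int|\nabla y_n^{-1}|^q=\int_\Omega J_n|F_n^{-1}|^q\le C_q$. Morrey's inequality on the ball gives $r\le C_qR^{1-d/q}$. Choose $q$ with $1-d/q=1/(1+\alpha)$. ∎

The sequence $y_n$ is bounded in $L^\infty(0,T;W^{1,q})\cap W^{1,\infty}(0,T;L^2)$. Hence $y_n$ and $\underline y_n$ converge uniformly on $\overline Q$ to a continuous map $y$.

Lemma 3 with $\alpha=1$ and the injectivity of $y_n(t)$ give, in the limit,
$$|y(t,X)-y(t,X')|\ge c\min\{|X-X'|,\delta(X)\}^2,$$
$$B(y(t,X),cr^2)\subset\mathcal O\cap y(t,\overline B(X,r))\qquad(r<\delta(X)).$$
This proves assertion 2. It also shows that $Y(t,X)=(t,y(t,X))$ is a homeomorphism of $Q$ onto an open set $\mathcal Q$. By Lemma 3, every compact subset of $\mathcal Q$ lies in $\mathcal Q_n$ for large $n$.

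Passing to the limit in (11) for continuous functions shows that the push-forward $Y_\#(dt\,dX)$ has a density $\rho\in L^2$. Thus $|Y_n^{-1}(E)|+|Y^{-1}(E)|\le C|E|^{1/2}$ for Borel sets $E$. Lusin's theorem now gives
$$f\circ Y_n\to f\circ Y\quad\text{in measure, for every Borel function }f.\tag{12}$$
Functions on $\mathcal Q$ are extended by zero when (12) is applied.

### 3.3. A Korn inequality with rough coefficients

The next proof uses the weighted-inequality approach to Korn's inequality [14].

**Lemma 4.** *For $2\le q<\infty$ and each $t$,*
$$\|L_n(t)\|_{L^q(\Omega)}+\|u_n(t)\|_{W^{1,q}(\Omega)}\le C_q\big(1+\|e_n(t)\|_{L^{8q}(\Omega_n(t))}\big).$$
*Moreover, $\int_{\mathcal Q_n}g(M|v_n|)\le C_M$ for every $M$.*

*Proof.* Suppress $t$, and put $a=\|e_n\|_{L^{4q}(\Omega_n)}$ and $\varrho=\operatorname{dist}(\cdot,\partial\Omega_n)$. Take a Whitney cover of $\Omega_n$ by balls $B_i$ of bounded overlap, with a subordinate partition of unity satisfying $|\nabla\chi_i|\le C/\varrho$.

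Let $A=\sum\chi_i(\nabla v_n)_{B_i}$. Then $\nabla A=\sum((\nabla v_n)_{B_i}-\nabla v_n)\otimes\nabla\chi_i$. Korn's inequality on the balls gives
$$\|\nabla v_n-A\|_{L^{4q}(\Omega_n)}+\|\varrho\nabla A\|_{L^{4q}(\Omega_n)}\le Ca.$$
Lemma 3 gives $\varrho\circ\underline y_n\ge c_\alpha\delta^{1+\alpha}$, so
$$\delta|\nabla(A\circ\underline y_n)|\le C\delta^{-\alpha}|\underline F_n|\,(\varrho|\nabla A|)\circ\underline y_n.$$
For $\alpha<1/(4q)$, the right side has $L^q$ norm at most $Ca$, by Hölder's inequality, Lemma 2 and (11). By (4) and (11), there is a constant matrix $A_0$ with $\|L_n-A_0\|_q\le Ca$.

By Lemma 3, $\Omega_n$ contains a ball of fixed radius. Integrate $A_0=(A_0-\nabla v_n)+\nabla v_n$ against a bump function on that ball and integrate the last term by parts. This gives
$$|A_0|\le C\int_\Omega\underline J_n(|L_n-A_0|+|u_n|)\le C(1+a).$$
So $\|L_n\|_q\le C(1+a)$. Apply this with $2q$ in place of $q$, and use $\nabla u_n=L_n\underline F_n$ and $\|u_n\|_2\le C$. The first claim follows.

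Next let $s=16d$, and choose $\Lambda\ge r_s$ with $g(\Lambda)=g(r_s)+\int_{\Omega_n}g(|e_n|)$. Splitting at $|e_n|=\Lambda$ gives
$$\int_{\Omega_n}|e_n|^s\le\Lambda^s(|\Omega_n|+1).$$
Hence $\|u_n\|_{W^{1,2d}}\le C(1+\Lambda)$. Use $\|u\|_\infty\le\theta\|u\|_{W^{1,2d}}+C_\theta\|u\|_2$ with small $\theta$ to obtain $M\|u_n\|_\infty\le\max(\Lambda,C_M)$. Apply $g$, integrate in time, and use (9) and $|\Omega_n|\le C$. ∎

Thus $u_n,\nabla u_n,L_n$ are bounded in every $L^q(Q)$, and $v_n,\nabla v_n$ in every $L^q(\mathcal Q_n)$. Since $g(2r)/g(r)\to\infty$, each sequence $g(M|v_n|)$ is equi-integrable. The inequality $M|Z_n|r\le g^*(|Z_n|)+g(Mr)$, with $M$ large, and (9) now show that
$$|Z_n|(1+|v_n|)\mathbf 1_{\mathcal Q_n}\quad\text{is equi-integrable.}\tag{13}$$
After extension by zero, we may assume $Z_n\rightharpoonup\bar Z$ in $L^1$ and $\Sigma_n\rightharpoonup\bar\Sigma$ in $L^2$.

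### 3.4. Convergence of the velocities

Let $\phi\in C_c^\infty(\mathcal O)$. By (6), (7) and the $L^1$ bound on $\sigma_n$, the sequence $k\mapsto\int u^k\cdot\phi(y^k)$ has total variation bounded independently of $n$. Apply Helly's theorem to a countable family of such $\phi$, dense in $C_0(\mathcal O)$. It follows that $\int u_n(t)\cdot\phi(y(t))$ converges for every $t\in(0,T]$ and every $\phi\in C_0(\mathcal O)$.

Every element of $C_c(\Omega)$ has the form $\phi\circ y(t)$. Hence $u_n(t)$ converges weakly in $L^2(\Omega)$ for each $t$. By dominated convergence, $u_n\to\dot y$ in $L^2(0,T;H^{-1})$. Interpolation with the bounds of Lemma 4 gives
$$u_n\to\dot y\quad\text{in every }L^q(Q).$$

Set $v=\dot y\circ Y^{-1}$. By (12), $(v_n-v)\circ Y_n\to0$ in measure. Since $|Y_n(E)|\le C|E|^{1/2}$, we conclude that
$$v_n\to v,\qquad\nabla v_n\rightharpoonup\nabla v\qquad\text{in every }L^q_{\rm loc}(\mathcal Q).$$
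By lower semicontinuity, $v,\nabla v\in L^q(\mathcal Q)$, and the functions $g(|e(v)|)$, $g(|v|)$, $g^*(|\bar Z|)$ are integrable on $\mathcal Q$.

Put $L=\nabla v\circ Y$ and $D=\operatorname{sym}L$. Since $\rho\in L^2$, we have $L\in L^q(Q)$ and $e^{M|D|}\in L^1(Q)$ for all $q$ and $M$.

### 3.5. Localized monotonicity

**Proposition 5.** *For every bounded Borel matrix field $G$ on $Q$ and every measurable $E\subset Q$,*
$$\limsup_{n\to\infty}\int_E\underline J_n\Big(\frac{\nu^2}2|L_n-L|^2-|\Sigma(\underline F_n)-G|^2\Big)\le0.$$

*Proof.* Take a cylinder $U=(a_0,a_1)\times B\Subset\mathcal Q$ and let $\eta=\chi^2$ with $\chi\in C_c^\infty(U)$. Write $e=e(v)$, $\bar\sigma=\bar\Sigma+\mathbb Ve+\bar Z$ and $\mathcal M=\partial_t+v\cdot\nabla$. Unmarked integrals are over $U$.

*Step 1: a local energy inequality.* Test (6) with $h\eta(t_{k-1})v^k$. Use $(u^k-u^{k-1})\cdot u^k\ge\frac12(|u^k|^2-|u^{k-1}|^2)$ and sum by parts. For large $n$,
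$$\int\underline\eta\,\sigma_n:e_n+\int\sigma_n:(v_n\otimes\nabla\underline\eta)+\varepsilon\int_0^T(v_n,\underline\eta v_n)_H\le\int_Q\tfrac12|u_n|^2\frac d{dt}\eta(t,y_n).$$
By Leibniz' rule and interpolation, for $t\in(a_0,a_1)$ and every $\theta>0$,
$$(v_n,\underline\eta v_n)_H\ge-C\|v_n\|_H\|v_n\|_{H^{m-1}(B)}\ge-\theta\|v_n\|_H^2-C_\theta\|v_n\|_{L^2(B)}^2.$$
By (7), the third term therefore has nonnegative lower limit. The second term converges, by (13) and Egorov's theorem. In the first term we may replace $\underline\eta$ by $\eta$, since $\sigma_n:e_n$ is bounded in $L^1$. Hence
$$\mathcal I:=\limsup\int\eta\,\sigma_n:e_n\le\int\tfrac12\rho|v|^2\mathcal M\eta-\bar\sigma:(v\otimes\nabla\eta).\tag{14}$$

*Step 2: removing the inertial term.* For test functions $\phi,f$ supported in $U$, (10) and the definition of $\rho$ give
$$\int\bar\sigma:\nabla\phi-\rho v\cdot\mathcal M\phi=0,\qquad\int\rho\,\mathcal Mf=0.$$
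For smooth $w$, take $\phi=\eta w$ and $f=\frac12\eta|w|^2$, and add both identities to (14):
$$\mathcal I\le\int\Big[\tfrac12\rho|w-v|^2\mathcal M\eta+\eta\rho(w-v)\cdot\mathcal Mw+\eta\bar\sigma:e(w)+\bar\sigma:((w-v)\otimes\nabla\eta)\Big].\tag{15}$$

We use Landes' time average [16],
$$w_\kappa(t)=\frac1\kappa\int_{a_0}^t\exp\Big(\frac{s-t}\kappa\Big)v(s)\,ds.$$
It belongs to every $W^{1,q}(U)$. As $\kappa\to0$, both $w_\kappa\to v$ and $\nabla w_\kappa\to\nabla v$ in every $L^q(U)$. Moreover,
$$(w_\kappa-v)\cdot\partial_tw_\kappa=-|w_\kappa-v|^2/\kappa\le0.$$

Insert a space-time mollification of $w_\kappa$ into (15) and remove the mollification. Then discard this nonpositive term and let $\kappa\to0$. In both limits only the terms containing $\bar Z$ need justification. We have
$$|\bar Z|(|e(w)|+|w|)\le2g^*(|\bar Z|)+g(|e(w)|)+g(|w|).$$
By Jensen's inequality, the last two terms are bounded by the corresponding averages of $\mathbf 1_U(g(|e|)+g(|v|))$. These averages converge in $L^1$, so Vitali's theorem applies. We obtain
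$$\mathcal I\le\int\eta\,\bar\sigma:e.\tag{16}$$

*Step 3: monotonicity.* Weak lower semicontinuity gives
$$\liminf\int\eta Z_n:e_n\ge\int\eta\big(g(|e|)+g^*(|\bar Z|)\big)\ge\int\eta\bar Z:e.$$
Subtract this from (16), and put $\tilde G=G\circ Y^{-1}$. The weak convergence of $e_n$ and $\Sigma_n$ yields
$$\limsup\int\eta\big[\mathbb V(e_n-e)+\Sigma_n-\tilde G\big]:(e_n-e)\le0.$$
By Young's inequality, $\limsup\int\eta(\nu^2|e_n-e|^2-|\Sigma_n-\tilde G|^2)\le0$. Korn's inequality for $\chi(v_n-v)$ then gives
$$\limsup\int\eta\Big(\frac{\nu^2}2|\nabla v_n-\nabla v|^2-|\Sigma_n-\tilde G|^2\Big)\le0.$$

Let $f_n$ be the integrand in the proposition. It is bounded in $L^2(Q)$. Change variables by $Y_n$, and use (11) and (12), to get $\limsup\int_Q(\eta\circ Y)f_n\le0$. Since $Y$ is a homeomorphism and $U,\chi$ are arbitrary, every weak limit point of $f_n$ is nonpositive a.e. This proves the proposition. ∎

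### 3.6. Strong convergence of the deformation gradients

For a.e. $X$, **define** $F(\cdot,X)$ as the solution of $\dot F=LF$ with $F(0)=\nabla y_0$. We show that $F_n\to F$.

Let $\Theta(F)=|F|^\ell+|F^{-1}|^\ell$, where $\ell\ge2$ is so large that
$$J|\Sigma(F)|^2+J+J^{-1}(1+|F|^2)\le C\Theta(F)^2\qquad\text{on }GL^+(d).$$
Along $\dot F=AF$ we have $\frac d{dt}\Theta(F)=K(F):A$, where
$$K(F)=\ell\big(|F|^{\ell-2}FF^\top-|F^{-1}|^{\ell-2}F^{-\top}F^{-1}\big).$$
The matrix $K$ is symmetric and $|K|\le\ell\Theta$.

For $R\ge1$ put
$$\Omega^R=\{X:\sup_{t\le T}\Theta(F(t,X))\le R\},\qquad\Delta_n=|F_n-F|^2+|\Theta(F_n)-\Theta(F)|^2.$$
The sets $\Omega^R$ exhaust $\Omega$ up to a null set. On $(0,T)\times\Omega^R$ we claim that
$$J_n|\Sigma(F_n)-\Sigma(F)|^2+J_n^{-1}|F_n-F|^2+|K(F_n)-K(F)|^2\le C_R\Delta_n,\tag{17}$$
$$|\Theta(F_n)-\Theta(F)|\,|D_n-D|\le C_R\big(J_n|L_n-L|^2+(1+|D_n|+|D|)\Delta_n\big).\tag{18}$$

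There are two cases.

- If $\Theta(F_n)\le2R$, both matrices lie in a fixed compact subset of $GL^+(d)$. There $\Sigma$ and $K$ are Lipschitz and $J_n^{\pm1}$ is bounded, which gives both inequalities.
- If $\Theta(F_n)>2R$, then $\Theta(F_n)-\Theta(F)\ge\Theta(F_n)/2\ge1$. Now (17) follows from the choice of $\ell$, and (18) from $|\Theta(F_n)-\Theta(F)|\le\Delta_n$.

By (8),
$$\frac d{dt}(F_n-F)=L_n(F_n-F)+(L_n-L)F+\mathcal R_nF_n,$$
$$\frac d{dt}(\Theta(F_n)-\Theta(F))=(K(F_n)-K(F)):D_n+K(F):(D_n-D)+K(F_n):\mathcal R_n.$$
The skew part of $L_n$ does not contribute to $(F_n-F):L_n(F_n-F)$. Using (17), (18) and $J_n\asymp\underline J_n$, we find
$$\dot\Delta_n\le C_R\Big((1+|D_n|+|D|)\Delta_n+\underline J_n|L_n-L|^2+|\mathcal R_n|\Theta(F_n)^2\Big).\tag{19}$$

Let $z(t)=\limsup_n\int_{\Omega^R}\Delta_n(t)$. The integrals here are uniformly bounded, by Lemma 2. Integrate (19) over $(0,t)\times\Omega^R$, noting that $\Delta_n(0)=0$, and consider the three terms.

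The last term tends to zero, by (8) and Lemma 2.

For the middle term, apply Proposition 5 with $G=\mathbf 1_{\Omega^R}\Sigma(F)$. Since $F_n=(I+O(\varepsilon))\underline F_n$, Lemma 2 gives $\Sigma(\underline F_n)-\Sigma(F_n)\to0$ in every $L^q(Q)$. By (17) and Fatou's lemma, the upper limit of the middle term is at most $C_R\int_0^tz$.

For the first term, split at $|D_n|+|D|=\Lambda$. All exponential moments of $|D_n|+|D|$ are bounded, and $\Delta_n$ is bounded in $L^2$. So the region above $\Lambda$ contributes at most $C_{R,M}e^{-M\Lambda}$, for every $M$.

Altogether,
$$z(t)\le C_R(1+\Lambda)\int_0^tz+C_{R,M}e^{-M\Lambda},$$
where $C_R$ does not depend on $M$ or $\Lambda$. Gronwall's inequality gives
$$z(t)\le C_{R,M}\exp\big(C_R(1+\Lambda)T-M\Lambda\big).$$
Choose $M>C_RT$ and let $\Lambda\to\infty$. Then $z\equiv0$.

### 3.7. Conclusion

For every $t$, we now have $F_n(t)\to F(t)$ in measure, and hence in every $L^q$. Thus $F=\nabla y$, $\det\nabla y>0$ a.e., and $\nabla\dot y=L\nabla y$. Proposition 5 and the bound on $\underline J_n^{-1}$ give $L_n\to L$ in measure.

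The sequence $\underline J_n(\Sigma(\underline F_n)+S(D_n))$ therefore converges in measure to $P\nabla y^\top$. It is equi-integrable on all of $Q$, by Lemma 2, (9), and
$$M\underline J_n|Z(D_n)|\le\underline J_n\big(g^*(|Z(D_n)|)+g(M)\big).$$
So it converges in $L^1(Q)$, and (10) yields (2). Assertion 1 follows from Lemmas 2 and 4. Inequality (3) follows from (7), Fatou's lemma and the weak convergence of $u_n(t)$. This proves Theorem A. ∎

## 4. Proof of Theorem B

If $\Phi(v)<\infty$, then $|e(v)|<r_*$ a.e. By Korn's inequality, $\|\nabla v\|_q\le C_q$ for all finite $q$. In particular $v$ is Hölder continuous with every exponent below one.

Put $\beta(E)=(r_*-|E|)^{-b/2}$. Condition (G2) gives
$$\beta^2\le C(1+\psi),\qquad|S|\le C\beta^{2+2/b}\le C'(1+S:E),\qquad|\psi''|\le C\beta^{2+4/b}.\tag{20}$$
It also gives $\psi''(E)[A,A]\ge c(|A|^2+|\beta'(E)A|^2)$ for $E\neq0$.

Write $\Pi=(S(E)-S(E')):(E-E')$. Integrating along the segment from $E'$ to $E$, and using the Cauchy–Schwarz inequality and the convexity of $\beta$, we obtain
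$$\begin{aligned}|E-E'|^2+|\beta(E)-\beta(E')|^2&\le C\Pi,\\ |S(E)-S(E')|^2&\le C(\beta(E)+\beta(E'))^{2+4/b}\,\Pi.\end{aligned}\tag{21}$$

### 4.1. The rate constraint produces no interior reaction stress

**Lemma 6.** *Let $v\in V$ and $\xi\in\partial\Phi(v)\subset V^*$, with $\omega\xi\in L^2$. Then $S=S(e(v))$ belongs to $L^1(\Omega)$, and*
$$-\operatorname{div}S=\xi,\qquad\int S:e(v)\le\langle\xi,v\rangle,$$
$$\|\omega\nabla^2v\|_2^2\le C\|\omega\xi\|_2^2+C(1+\Phi(v))^2.$$

*Proof.* Write $e=e(v)$ and $\beta=\beta(e)$. On the torus, take all cut-offs below equal to $1$.

*Step 1: the equation.* Comparing $v$ with $(1-s)v$ and letting $s\downarrow0$ gives $\int S:e\le\langle\xi,v\rangle$. By (20), $S$ and $f:=(r_*-|e|)^{-b-1}$ are integrable.

Let $\phi\in C_c^\infty(\Omega)$. Choose a cut-off $\chi\in C_c^\infty(\Omega;[0,1])$ equal to $1$ near $\operatorname{supp}\phi$. Denote mollification at scale $\epsilon$ by a subscript, and put
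$$s=\epsilon^{1/2},\qquad\tau=\epsilon^{1/4},\qquad w=(1-s)\big(v+\chi(v_\epsilon-v)\big).$$
Since $\|v_\epsilon-v\|_\infty\le C\epsilon^{3/4}$,
$$e(w)=(1-s)\big((1-\chi)e+\chi e_\epsilon\big)+s\,O(\epsilon^{1/4}).$$
Convexity and Jensen's inequality give $\Phi(w)\le\Phi(v)+O(s)$. Here we used $\int\chi(\psi(e)_\epsilon-\psi(e))=O(\epsilon)$. Also $\langle\xi,w-v\rangle=O(s)$.

As in the determinant bound of [12], integrability of the barrier gives a quantitative distance from the constraint. Indeed, on $\operatorname{supp}\phi$, Jensen's inequality yields
$$(r_*-|e_\epsilon|)^{-b-1}\le f_\epsilon\le C\epsilon^{-d}.$$
Hence $r_*-|e_\epsilon|\ge c\epsilon^{1/10}\gg\tau$, and so $|S(e(w+\tau\phi))|\le Cf_\epsilon$ there. By convexity,
$$\tau\int S(e(w+\tau\phi)):e(\phi)\ge\Phi(w+\tau\phi)-\Phi(w)\ge\tau\langle\xi,\phi\rangle-O(s).$$
Divide by $\tau$ and apply Vitali's theorem. Using both $\phi$ and $-\phi$, we get $\int S:e(\phi)=\langle\xi,\phi\rangle$. By mollification, this extends to compactly supported $\phi\in H^1$ with $e(\phi)\in L^\infty$.

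*Step 2: difference quotients.* Now let $\chi=(\delta-\kappa)_+^{5/4}$ with $\kappa>0$. Let $\partial^\tau$ be a coordinate difference quotient with $0<|\tau|<\kappa/2$, and set
$$I_\tau=\int\chi^2\,\partial^\tau S:\partial^\tau e.$$
Test the equation with $-\partial^{-\tau}(\chi^2\partial^\tau v)$. Both $\chi$ and its translates by $\pm\tau$ are at most $\omega$. By Korn's inequality, $\|\nabla(\chi\partial^\tau v)\|_2^2\le C(1+I_\tau)$. The discrete product rule then bounds the term containing $\xi$ by $C\|\omega\xi\|_2(1+I_\tau)^{1/2}$. Therefore
$$I_\tau\le C(1+\|\omega\xi\|_2^2)+C\int\chi|\nabla\chi|\,|\partial^\tau S|\,|\partial^\tau v|.\tag{22}$$

First use only $S\in L^1$ and $v\in C^{0,\alpha}$. This gives $\tau^2I_\tau=O(|\tau|^\alpha)$ for every $\alpha<1$. By (21), $\beta\in H^s_{\rm loc}$ for all $s<1/2$. Thus $\beta\in L^r_{\rm loc}$ for all $r<2d/(d-1)$, and in particular for some $r>2+4/b$.

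Now apply both parts of (21) and Young's inequality in (22), and let $\tau\to0$. Since $|\nabla^2v|\le C|\nabla e|$,
$$\int\chi^2(|\nabla^2v|^2+|\nabla\beta|^2)\le C(1+\|\omega\xi\|_2^2)+C\int|\nabla\chi|^2\beta^{2+4/b}|\nabla v|^2<\infty.$$

We have $|\nabla\chi|^2\le C\chi^{2/5}$. The assumption $b>10d$ says exactly that $\frac{d-1}{5d}+\frac45+\frac2b<1$. Hölder's, Sobolev's and Young's inequalities therefore bound the last term by
$$C\|\chi\beta\|_{2d/(d-1)}^{2/5}\|\beta\|_2^{8/5+4/b}\le\tfrac12\|\chi\nabla\beta\|_2^2+C(1+\|\beta\|_2)^{2+5/b}.$$
Finally, $\|\beta\|_2^2\le C(1+\Phi(v))$. Absorb the gradient term and let $\kappa\to0$. ∎

### 4.2. The scheme

We need a smoothing operator $\mathcal S_h$ on $\{\Phi<\infty\}$. On the torus, use mollification at scale $h$.

In a domain, first note that $|v|\le C\delta$. Indeed, the zero extension of $v$ satisfies
$$|(v(x)-v(x'))\cdot(x-x')|\le r_*|x-x'|^2.$$
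Let $x'$ range over an exterior ball of radius $c\delta(x)$ within distance $C\delta(x)$ of $x$; the bound follows.

Choose a cut-off $\chi_h$ that vanishes for $\delta\le2h$, equals $1$ for $\delta\ge5h$, and satisfies $|\nabla^j\chi_h|\le Ch^{-j}$. Let $\mathcal S_hv$ be the mollification of $\chi_hv$ at scale $h$.

In both cases, $w=\mathcal S_hv$ satisfies
$$|e(w)|\le C,\qquad\|w-v\|_\infty\le Ch^{1/2},\qquad\|\omega\nabla^2w\|_2\le C(1+\|\omega\nabla^2v\|_2).\tag{23}$$
In a domain, also $|w|\le C\delta$.

Start from $y_h(0)=y_0$ and $v^0=v_0$, and put $t_k=kh$. Write $\mathsf F=\nabla y_h\circ y_h^{-1}$ and $\rho=1/\det\mathsf F$, with a superscript $k$ for the value at $t_k$. Let $v^k$ minimize over $V$
$$\Phi(v)+\int_\Omega\frac{\rho^{k-1}}{2h}|v-v^{k-1}|^2+\rho^{k-1}(v^{k-1}\cdot\nabla v^{k-1})\cdot v+\Sigma(\mathsf F^{k-1}):e(v).$$
With $a^k=(v^k-v^{k-1})/h$, this means
$$\xi^k:=\operatorname{div}\Sigma(\mathsf F^{k-1})-\rho^{k-1}(a^k+v^{k-1}\cdot\nabla v^{k-1})\in\partial\Phi(v^k).\tag{24}$$
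On $(t_{k-1},t_k]$, continue $y_h$ by the flow of $w=\mathcal S_hv^k$. Then
$$\partial_t\mathsf F+w\cdot\nabla\mathsf F=\nabla w\,\mathsf F,\qquad\partial_t\rho+\operatorname{div}(\rho w)=0.\tag{25}$$

### 4.3. Estimates on $[0,T]$

By (5) and (23), $N(\mathsf F)\le C$.

We also have $\|v^k\|_{W^{1,q}}\le C_q$. In a domain this is Korn's inequality. On the torus, let $p^k=\int\rho^kv^k$, so that $\|v^k-p^k\|_\infty\le C$. Testing (24) with constants and using (25) gives
$$|p^k-p^{k-1}|\le Ch(1+|p^k|+|p^{k-1}|).$$
Hence $p^k$ is bounded for small $h$.

Differentiating (25) gives
$$(\partial_t+w\cdot\nabla)\partial_i\mathsf F=\nabla w\,\partial_i\mathsf F-\sum_j\partial_iw_j\,\partial_j\mathsf F+(\nabla\partial_iw)\mathsf F.$$
Multiply by $\omega^2\partial_i\mathsf F$ and sum over $i$. The first two terms on the right then involve only $e(w)$. Since $|w\cdot\nabla\omega|\le C\omega$,
$$\frac d{dt}\|\omega\nabla\mathsf F\|_2^2\le C\big(1+\|\omega\nabla\mathsf F\|_2^2+\|\omega\nabla^2v^k\|_2^2\big).\tag{26}$$
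This computation is justified by smoothing the initial value in the linear equation (25).

Let $z(t)=1+\sup_{s\le t}\|\omega\nabla\mathsf F(s)\|_2^2$. Since $w/\omega$ is bounded in $L^2$, (25) gives $\|\partial_t\mathsf F\|_1\le Cz^{1/2}$.

Sum the inequalities $\Phi(v^j)-\Phi(v^{j-1})\le\langle\xi^j,v^j-v^{j-1}\rangle$ over $j\le k$. Sum the elastic term by parts and use $|e(v^j)|\le r_*$. This yields
$$\Phi(v^k)+c\sum_{j\le k}h\|a^j\|_2^2\le C+C\int_0^{t_{k-1}}\|\partial_t\mathsf F\|_1\le Cz(t_{k-1})^{1/2}.\tag{27}$$
Lemma 6 now gives $\|\omega\nabla^2v^k\|_2^2\le C(\|a^k\|_2^2+z(t_{k-1}))$. Inserting this into (26) and using (27), we find
$$z(t_k)\le C+Cz(t_k)^{1/2}+C\sum_{j\le k}hz(t_{j-1}).$$
By Young's inequality and the discrete Gronwall lemma, $z\le C$ and $\sum h\|a^k\|_2^2\le C$.

### 4.4. Passage to the limit

Let $h\to0$ along a subsequence, chosen diagonally in $T$. The estimates give the following convergences.

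- The affine interpolants of $v^k$ are bounded in $H^1(0,T;L^2)\cap L^\infty(0,T;W^{1,q})$. They converge uniformly to some $v$, as do the piecewise constant interpolants and $w$.
- The fields $\mathsf F$ are bounded in $L^\infty(Q)$, $L^\infty(0,T;H^1_{\rm loc})$ and $W^{1,\infty}(0,T;L^1)$. They converge in $C([0,T];L^2)$. We keep the symbols $\mathsf F,\rho$ for the limits.
- The maps $y_h$ are uniformly bi-Lipschitz in space and Lipschitz in time. They converge uniformly to $y$, with $\dot y=v\circ y$ and $\nabla y=\mathsf F\circ y$.

Put $a=\partial_tv+v\cdot\nabla v$, so that $\ddot y=a\circ y\in L^2(Q)$.

In the variational inequality (24), the elastic stress converges strongly in $L^2$. The inertial term converges weakly in $L^2$ and is paired with a strongly convergent velocity. Lower semicontinuity of $\Phi$ therefore gives
$$\xi:=\operatorname{div}\Sigma(\mathsf F)-\rho a\in\partial\Phi(v)\qquad\text{for a.e. }t.$$
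By Lemma 6 and (20),
$$\rho a=\operatorname{div}\big(\Sigma(\mathsf F)+S(e(v))\big),\qquad\|S(e(v))\|_1\le C(1+\|a\|_2).\tag{28}$$

For $\varphi\in C_c^\infty(\Omega)$, the Lipschitz function $\varphi\circ y(t)^{-1}$ is an admissible test function in (28). Changing variables gives (1). The stated regularity follows from the bounds above. Finally,
$$\int S(e(v)):e(v)\le\langle\xi,v\rangle=-\frac d{dt}\int_\Omega\Big(\tfrac12|\dot y|^2+W(\nabla y)\Big),$$
which gives (3).

### 4.5. Uniqueness on the two-dimensional torus

We use Yudovich's argument, as in [13]. Take two solutions in the stated class with the same data. Their spatial fields $v_i,\mathsf F_i$ belong to $H^1(Q)\cap L^\infty(Q)$. They satisfy (28), and (25) with $w=v_i$.

Set $u=v_1-v_2$ and $G=\mathsf F_1-\mathsf F_2$. With $\sigma_i$ the Cauchy stresses,
$$\rho_1(\partial_t+v_1\cdot\nabla)u+\rho_1\,u\cdot\nabla v_2+(\rho_1-\rho_2)a_2=\operatorname{div}(\sigma_1-\sigma_2),$$
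$$(\partial_t+v_1\cdot\nabla)G=\nabla v_1\,G+\nabla u\,\mathsf F_2-u\cdot\nabla\mathsf F_2.$$
Test these with $u$ and $G$. The first test is admissible because $e(u)$ is bounded. The quadratic terms involve only the bounded fields $e(v_i)$.

Put $\mathcal E=\int\rho_1|u|^2+|G|^2$ and $k=|a_2|+|\nabla\mathsf F_2|\in L^2(Q)$. Then
$$\mathcal E'+\nu\|\nabla u\|_2^2\le C\mathcal E+C\mathcal E^{1/2}\|\nabla u\|_2+C\int k|G||u|.$$
In two dimensions, $\|u\|_q\le C\sqrt q\,\|u\|_{H^1}$. Since $G$ is bounded, for $q\ge4$,
$$\int k|G||u|\le C\sqrt q\,\|k\|_2\|u\|_{H^1}\mathcal E^{1/2-1/q}.$$
As $\mathcal E$ is bounded, it follows that $\mathcal E'\le Cq(1+\|k\|_2^2)\mathcal E^{1-2/q}$, with $C$ independent of $q$. Since $\mathcal E(0)=0$,
$$\mathcal E(t)\le\Big(2C\int_0^t(1+\|k\|_2^2)\,ds\Big)^{q/2}.$$
Letting $q\to\infty$ shows that $\mathcal E=0$ as long as the bracket is below $1$. Finitely many repetitions cover $[0,T]$. This proves Theorem B. ∎
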